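# Kodaira vanishing and Iitaka's conjecture for threefolds in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Kodaira vanishing fails for Calabi–Yau threefolds in characteristic two. The example is simply connected and arises from a quartic threefold as the quotient by a twisted vector field. In degree one, no such failure is possible in characteristic at least five. We also show that Iitaka's conjecture on the subadditivity of Kodaira dimension, formulated with the generic fiber, is false for smooth projective threefolds in characteristics two and three. Here we twist the cuspidal cubic over a supersingular K3 surface. Both counterexamples are governed by cohomology classes of negative divisors that are killed by Frobenius.

**Contents**

1. Introduction
2. Classes killed by Frobenius
3. A quotient of projective four-space
4. The Calabi–Yau threefold
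5. Vanishing in larger characteristics
6. Weil divisors on supersingular K3 surfaces
7. Twisted cuspidal curves and Kodaira dimension

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. This paper answers two questions on smooth projective threefolds over $k$, both in the negative. The first concerns *Calabi–Yau threefolds*, defined by
$$\omega_X\simeq\mathcal O_X\quad\text{and}\quad H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0 .$$
For these, Kodaira vanishing would assert that $H^i(X,\mathcal L)=0$ for all ample invertible sheaves $\mathcal L$ and all $i>0$.

Raynaud [Ra] discovered that Kodaira vanishing fails for surfaces in positive characteristic. It also fails for Fano varieties of higher dimension [LR, To], but it holds for surfaces with trivial canonical class. Calabi–Yau threefolds are the next case. Hirokado [Hi] and Schröer [Sc] found examples that do not lift to characteristic zero, so the theorem of Deligne and Illusie [DI] cannot decide the matter. Partial results are due to Takayama [Ta], and to our knowledge the question has remained open. Our first main result settles it.

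**Theorem** (see Theorem 4.2). *For $p=2$, there is a simply connected Calabi–Yau threefold $X$ with an ample invertible sheaf $\mathcal L$ such that*
$$H^2(X,\mathcal L)\neq0\quad\text{and}\quad H^1(X,\mathcal L^{\otimes2})\neq0 .$$

So the vanishing fails in both middle degrees. The same threefold carries non-zero global one-forms, as well as a stable vector bundle that violates Bogomolov's inequality (Corollary 4.3).

The construction is explicit. Consider the derivation $\delta=\sum x_i^2\,\partial/\partial x_i$ of $k[x_0,\dots,x_4]$ and a general cubic form $c$. Then $X$ is the quotient by $\delta$ of the quartic threefold $\delta(c)=0$.

Derivations of this shape were used by Hirokado [Hi] and Maddock [Ma]. The closest earlier work is the irregular Fano fourfold of Waldron and Witaszek [WW]. From it we take the idea of placing a possibly singular hypersurface inside the regular locus of a foliation, and checking smoothness only after passing to the quotient.

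In degree one, the phenomenon is confined to small primes. Kollár's method [Ko, Section II.6] directly rules out $p\geq11$, and a count of curves of degree one sharpens this.

**Theorem** (see Theorem 5.1). *Suppose $p\geq5$. On a smooth projective threefold $X$ with $-K_X$ nef, we have $H^1(X,\mathcal L^{\otimes-1})=0$ for every ample invertible sheaf $\mathcal L$.*

For Calabi–Yau threefolds, we do not decide the case $p=3$, nor the vanishing of $H^2(X,\mathcal L^{\otimes-1})$ for odd $p$.

The second question is *Iitaka's conjecture* $C_{n,m}$. Let $f\colon X\to Y$ be a morphism of smooth projective varieties of dimensions $n>m$, with $f_*\mathcal O_X=\mathcal O_Y$ and geometrically integral generic fiber $X_\eta$. The conjecture predicts
$$\kappa(X)\geq\kappa(X_\eta)+\kappa(Y),\tag{1.1}$$
where $\kappa(X_\eta)$ is formed with the dualizing sheaf of the regular scheme $X_\eta$.

Chen and Zhang [CZ] proved this for surfaces in all characteristics, and for smooth generic fibers of dimension one. For threefolds with smooth generic fiber and $p>5$, it is due to Ejiri and Zhang [EZ]. Cascini, Ejiri, Kollár and Zhang [CEKZ] then showed that (1.1) can fail in higher dimensions, using iterated fiber products of Tango–Raynaud surfaces. Our last main result shows that it already fails in the smallest possible dimension.

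**Theorem** (see Theorem 7.2). *For $p=2$ and $p=3$, there is a smooth projective threefold $X$ with a quasielliptic fibration $X\to Y$ over a K3 surface such that $\kappa(X)=-\infty$. Thus $C_{3,2}$ is false.*

The generic fiber is regular but not smooth, so the variant of the conjecture for smooth fibers is not affected. The twisting procedure is that of Raynaud [Ra] and Mukai [Mu]. What is new is that it can be carried out over a base with trivial canonical class.

The paper is organized as follows. Section 2 recalls how Frobenius turns a non-vanishing into gluing data. In Section 3 we study the quotient of an open set in $\mathbb P^4$ by $\delta$, and in Section 4 we find the Calabi–Yau threefold inside it. Section 5 treats $p\geq5$. In Section 6 we exhibit Weil divisors with non-vanishing cohomology on singular K3 surfaces. These are used in Section 7 to twist the cuspidal cubic.

## 2. Classes killed by Frobenius

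Let $Y$ be a normal projective variety of dimension at least two, with function field $K$. For a Weil divisor $D$, we regard $\mathcal O_Y(D)$ as a subsheaf of $K$. We call $D$ *ample* if some positive multiple is an ample Cartier divisor. For Cartier divisors, the following is well known (compare [Mu] and [Ko, Section II.6]).

**Lemma 2.1.** *Suppose that $D$ is ample and $H^1(Y,\mathcal O_Y(-D))\neq0$. After replacing $D$ by $p^rD$ for some $r\geq0$, there are an affine open covering $Y=\bigcup V_i$ and functions*
$$f_i\in\Gamma(V_i,\mathcal O_Y(-pD))\quad\text{and}\quad g_{ij}\in\Gamma(V_i\cap V_j,\mathcal O_Y(-D))$$
*such that $f_i-f_j=g_{ij}^p$, and no $f_i$ is a $p$-th power in $K$.*

*Proof.* Each $\mathcal O_Y(-nD)$ is a twist of one of finitely many reflexive sheaves by a power of a fixed ample invertible sheaf. Reflexive sheaves on $Y$ have depth at least two at closed points. So the Enriques–Severi–Zariski lemma gives $H^1(Y,\mathcal O_Y(-nD))=0$ for $n\gg0$.

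Taking $p$-th powers defines additive maps $\mathcal O_Y(-nD)\to\mathcal O_Y(-pnD)$. Apply these repeatedly to a non-zero cohomology class, and stop at the last non-zero image. After replacing $D$, we obtain a Čech cocycle $(g_{ij})$ for $\mathcal O_Y(-D)$ that is not a coboundary, whereas $g_{ij}^p=f_i-f_j$ is one.

If one $f_i$ is a $p$-th power, then all of them are, say $f_i=h_i^p$. Comparing valuations gives $h_i\in\Gamma(V_i,\mathcal O_Y(-D))$. Then $g_{ij}=h_i-h_j$, a contradiction. ∎

## 3. A quotient of projective four-space

In this section and the next, we assume $p=2$. Let $S=k[x_0,\dots,x_4]$, write $S_n$ for its homogeneous components, and set
$$\delta=\sum_{i=0}^4x_i^2\frac{\partial}{\partial x_i}.$$
This derivation raises degrees by one. Its square is a derivation that kills all $x_i$, so $\delta^2=0$. The invariant cubics
$$m_{ij}=\delta(x_ix_j)=x_ix_j(x_i+x_j)\qquad(i<j)$$
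are the $2\times2$ minors of the matrix with rows $(x_0,\dots,x_4)$ and $(x_0^2,\dots,x_4^2)$. Hence the open sets $D_+(m_{ij})$ cover $U=\mathbb P^4\smallsetminus\mathbb P^4(\mathbb F_2)$.

Fix $m=m_{ij}$, and consider the graded rings
$$B=S[1/m]\quad\text{and}\quad A=\operatorname{Ker}(\delta\colon B\to B).$$
The element $t=x_ix_j/m$ has degree $-1$ and satisfies $\delta(t)=1$. Its square $f=t^2$ lies in $A$.

**Proposition 3.1.** *We have $B=A\oplus At=A[T]/(T^2-f)$. The $k$-algebra $A$ is smooth and contains a unit of degree one. The differential $df\in\Omega^1_A$ vanishes nowhere, and*
$$\Omega^1_B=(N\otimes_AB)\oplus B\,dt,\qquad\text{where }N=\Omega^1_A/A\,df .$$

*Proof.* For $b\in B$, both $\delta(b)$ and $b+t\delta(b)$ lie in $A$. So $B=A+At$, and applying $\delta$ shows that the sum is direct.

The ring $A$ lies between $B^2$ and $B$, hence is of finite type over $k$. It is regular because $B$ is regular and faithfully flat over it. The required unit is $m/x_i^2$.

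The presentation of $B$ over $A$ gives the formula for $\Omega^1_B$. Both $\Omega^1_A$ and $\Omega^1_B$ are locally free of rank five, so $df$ has no zeros. ∎

The spectra of the degree-zero parts $A_0$ glue to a smooth fourfold $Z$. It comes with a finite flat universal homeomorphism $\pi\colon U\to Z$ of degree two. The graded pieces $A_n$ define invertible sheaves $\mathcal O_Z(n)=\mathcal O_Z(1)^{\otimes n}$, with $\pi^*\mathcal O_Z(1)=\mathcal O_U(1)$. The schemes $\operatorname{Spec}(A)$ glue to the corresponding $\mathbb G_m$-torsor $\tilde Z\to Z$. By the proposition, we have locally split exact sequences
$$0\longrightarrow\mathcal O_Z(n)\longrightarrow\pi_*\mathcal O_U(n)\overset{\delta}{\longrightarrow}\mathcal O_Z(n+1)\longrightarrow0 .\tag{3.1}$$

**Proposition 3.2.** *The differentials $df$ glue to a section of $\Omega^1_Z(-2)$. Moreover, $\omega_Z\simeq\mathcal O_Z(-4)$.*

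*Proof.* On an overlap, two elements $t,t'$ as above differ by an invariant $a$. So $f'=f+a^2$ and $df'=df$. Writing $f=f_0u^{-2}$ with a unit $u\in A_1$, we get $df=u^{-2}df_0$. This gives the first assertion.

For the second, write the volume form of $B$ as
$$dx_0\wedge\dots\wedge dx_4=\alpha\wedge dt ,$$
with a unique generator $\alpha$ of $\Lambda^4N\otimes_AB$. The Lie derivative along $\delta$ kills the left side, because $\delta$ has divergence zero. It also kills $dt$ and the image of $\Omega^1_A$. Thus $(1\otimes\delta)(\alpha)=0$. This means that $\alpha$ lies in $\Lambda^4N$, and it is a generator by faithful flatness.

The form $\alpha$ does not depend on $t$, because $\alpha\wedge da=0$ in $\Lambda^5\Omega^1_B$ for all $a\in A$. Consequently the forms $\alpha\wedge df$ glue to a nowhere vanishing five-form on $\tilde Z$. Since $\alpha$ has degree $6$ and $df$ has degree $-2$, this form is homogeneous of degree $4$. In other words, $\omega_Z(4)$ is trivial. ∎

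## 4. The Calabi–Yau threefold

We keep the notation of the previous section. For each cubic form $c\in S_3$, the quartic $\delta(c)$ is invariant, hence a global section of $\mathcal O_Z(4)$. Write
$$X\subset Z\quad\text{and}\quad H\subset\mathbb P^4$$
for its zero schemes, and set $\mathcal L=\mathcal O_Z(1)|_X$.

**Proposition 4.1.** *For general $c$, the scheme $X$ is a smooth connected projective threefold and $\mathcal L$ is ample. The quartic $H$ is integral and equals $\pi^{-1}(X)$.*

*Proof.* The quartics $\delta(x_i^3)=x_i^4$ have no common zero. So a general $H$ avoids the finite set $\mathbb P^4(\mathbb F_2)$, and $H=\pi^{-1}(X)$. The map $H\to X$ is then a finite homeomorphism through which the Frobenius map of $H$ factors. Hence $X$ is connected and projective, and $\mathcal L$ is ample because its pullback $\mathcal O_H(1)$ is ample.

For smoothness, fix a closed point $z\in\tilde Z$, say in the chart $\operatorname{Spec}(A)$ for $m=m_{ij}$. We claim that the linear map
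$$S_3\longrightarrow k\oplus(\Omega^1_A\otimes\kappa(z)),\qquad c\longmapsto\big(\delta(c)(z),\ d\delta(c)(z)\big)\tag{4.1}$$
has rank at least five. We use three kinds of monomials.

(i) For $c=x_i^3$, the quartic $\delta(c)$ is the square of the unit $x_i^2\in A$. So its value is non-zero and its differential vanishes.

(ii) For $c=x_ix_j^2$, we have $\delta(c)=x_i^2x_j^2=m^2f$. The differential $m^2df$ is non-zero at $z$ by Proposition 3.1, and maps to zero in $\Omega^1_B$.

(iii) For $c=x_rx_sx_l$ with distinct indices, the image of $d\delta(c)$ in $\Omega^1_B$ is
$$\det\begin{pmatrix}x_r&x_s&x_l\\ x_r^2&x_s^2&x_l^2\\ dx_r&dx_s&dx_l\end{pmatrix}.$$
At the point over $z$, the vectors $(x_0,\dots,x_4)$ and $(x_0^2,\dots,x_4^2)$ are linearly independent. The above determinants span their annihilator, which has dimension three.

By (ii) and (iii), the differentials span a space of dimension at least four. Together with (i), this proves the claim.

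The cubics for which $X$ is singular at the image of $z$ form the kernel of (4.1). So they have codimension at least five in $S_3$. Since $\dim Z=4$, a general $c$ gives a smooth $X$.

Finally, $H$ is irreducible, being homeomorphic to $X$. If it were not reduced, the quartic $\delta(c)$ would be a square in $S$. By (iii), this is not the case for general $c$. ∎

From now on, $c$ is general. We come to the first main result.

**Theorem 4.2.** *The scheme $X$ is a simply connected Calabi–Yau threefold. The ample sheaf $\mathcal L$ has $\mathcal L^3=2$, and*
$$h^0(\mathcal L)=h^1(\mathcal L)=0,\qquad h^2(\mathcal L)=h^1(\mathcal L^{\otimes-1})=1,\qquad h^1(\mathcal L^{\otimes2})\neq0 .$$

*Proof.* Proposition 3.2 and the adjunction formula give $\omega_X\simeq\mathcal O_X$. The map $H\to X$ has degree two, so $\mathcal L^3=4/2=2$. It is a universal homeomorphism, and hypersurfaces in $\mathbb P^4$ are simply connected [SGA2, Exposé XII]. So $X$ is simply connected.

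The sequences (3.1) remain exact when restricted to $X$. We have $H^1(H,\mathcal O_H(n))=0$ for all $n$, and $H^0(H,\mathcal O_H(n))=S_n$ for $n\leq3$. For $n\leq3$, we thus get exact sequences
$$0\to H^0(X,\mathcal L^{\otimes n})\to S_n\overset{\delta}{\to}H^0(X,\mathcal L^{\otimes n+1})\to H^1(X,\mathcal L^{\otimes n})\to0 .\tag{4.2}$$
Here $H^0(X,\mathcal L^{\otimes n+1})$ is the space of $\delta$-invariants in $(S/\delta(c)S)_{n+1}$. We go through the cases $n=-1,0,1,2$.

For $n=-1$, we get $H^1(X,\mathcal L^{\otimes-1})=H^0(X,\mathcal O_X)=k$. Serre duality gives $h^2(\mathcal L)=1$.

The map $\delta\colon S_1\to S_2$ is injective, so $H^0(X,\mathcal L)=0$. The case $n=0$ now gives $H^1(X,\mathcal O_X)=0$, and Serre duality gives $H^2(X,\mathcal O_X)=0$. Hence $X$ is a Calabi–Yau threefold.

The cubics $m_{ij}$ are linearly independent. So the kernel of $\delta\colon S_2\to S_3$ is spanned by the squares $x_i^2=\delta(x_i)$. Thus $H^0(X,\mathcal L^{\otimes2})=\delta(S_1)$ has dimension five, and the case $n=1$ gives $H^1(X,\mathcal L)=0$.

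Finally, the cubic $c$ is invariant modulo $\delta(c)$, so it defines a section of $\mathcal L^{\otimes3}$. It does not lie in $\delta(S_2)$, because $\delta^2=0$ and $\delta(c)\neq0$ in $S$. The case $n=2$ gives $H^1(X,\mathcal L^{\otimes2})\neq0$. ∎

This has the following consequences.

**Corollary 4.3.** *The Calabi–Yau threefold $X$ has the following properties:*

*(i) There is an inclusion $\mathcal L^{\otimes2}\subset\Omega^1_X$. In particular, $h^0(\Omega_X^1)\geq5$.*

*(ii) There is a slope-stable vector bundle $\mathcal E$ of rank two with $(4c_2(\mathcal E)-c_1(\mathcal E)^2)\cdot\mathcal L<0$.*

*(iii) It lifts neither to $W_2(k)$ nor to a complete discrete valuation ring of characteristic zero.*

*Proof.* (i) Restrict the section of Proposition 3.2 to $X$. The cover $H\to X$ is locally obtained by adjoining a square root of $f_0$. Since $H$ is reduced, $f_0$ is not a square in the function field of $X$. So $df_0\neq0$ on $X$.

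(ii) Take the non-split extension $0\to\mathcal L^{\otimes-1}\to\mathcal E\to\mathcal O_X\to0$. The number in question is $-\mathcal L^3=-2$.

The group $\operatorname{Pic}(H)$ is generated by $\mathcal O_H(1)$, by [SGA2, Exposé XII]. So every invertible sheaf on $X$ is numerically equivalent to $\mathcal L^{\otimes a}$ for some integer $a$. A destabilizing invertible subsheaf of $\mathcal E$ would have $a\geq0$. It would then map isomorphically onto $\mathcal O_X$ and split the extension.

(iii) A lifting to $W_2(k)$ forces $H^1(X,\mathcal L^{\otimes-1})=0$, by [DI, Corollaire 2.8].

Suppose that $X$ lifts to a complete discrete valuation ring of characteristic zero. Since $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$, the sheaf $\mathcal L$ lifts and the canonical sheaf stays trivial. On the generic fiber, Kodaira vanishing gives $h^0=\chi(\mathcal L)=1$ for the lift of $\mathcal L$. This contradicts semicontinuity, because $h^0(\mathcal L)=0$. ∎

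## 5. Vanishing in larger characteristics

We now show that a non-vanishing in degree one cannot occur for $p\geq5$. The first two steps of the proof follow [Ko, Section II.6].

**Theorem 5.1.** *Suppose $p\geq5$. Let $X$ be a smooth projective threefold with $-K_X$ nef. Then $H^1(X,\mathcal L^{\otimes-1})=0$ for every ample invertible sheaf $\mathcal L$.*

*Proof.* Suppose not. After replacing $\mathcal L=\mathcal O_X(D)$ by a power, Lemma 2.1 provides functions $f_i$ and $g_{ij}$. Refining the covering, we may assume that $D$ has an equation $d_i$ on $V_i$. The hypersurfaces
$$z_i^p=f_i/d_i^p\quad\text{in }V_i\times\mathbb A^1$$
glue along $d_iz_i-d_jz_j=g_{ij}$ to a finite flat cover $\pi\colon H\to X$ of degree $p$. The scheme $H$ is integral because the $f_i$ are not $p$-th powers. It is locally a hypersurface, and adjunction gives
$$K_H=\pi^*K_X-(p-1)M,\qquad\text{where }M=\pi^*D .$$

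Let $H'$ be the normalization of $H$. Take a general complete intersection curve $\Gamma\subset H'$ through a general point. It lies in the smooth locus. Since the conductor is effective, we have $-K_{H'}\cdot\Gamma\geq(p-1)M\cdot\Gamma$.

The theorem of Miyaoka and Mori [Ko, Theorem II.5.8] yields, through each point of $\Gamma$, a rational curve $R$ with
$$M\cdot R\leq 2\dim(H')\,\frac{M\cdot\Gamma}{-K_{H'}\cdot\Gamma}\leq\frac{6}{p-1}<2 .$$
So there is a morphism $\varphi\colon\mathbb P^1\to H$ of $M$-degree one whose image meets the smooth locus. We may assume $\varphi(0)\neq\varphi(\infty)$.

As $H$ is locally of complete intersection, [Ko, Theorem II.1.3] gives an irreducible component $T\subset\operatorname{Hom}(\mathbb P^1,H)$ through $\varphi$ with
$$\dim T\geq-\deg\varphi^*K_H+3\geq p+2\geq7 .$$
Consider the evaluation map $T\to H\times H$ at $0$ and $\infty$. Suppose that a fiber over a pair of distinct points has dimension at least two. Then bend-and-break degenerates our curve to a reducible or non-reduced cycle [De, Proposition 3.2], which is impossible in degree one. So these fibers have dimension at most one, and the evaluation map is dominant.

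Thus for a general smooth point $x\in H$, the curves of degree one through $x$ sweep out a dense subset. On the other hand, $M^3=pD^3>1$. So for $n\gg0$, some non-zero section of $\mathcal O_H(nM)$ vanishes to order greater than $n$ at $x$. It must vanish on each of these curves, a contradiction. ∎

## 6. Weil divisors on supersingular K3 surfaces

For the rest of the paper, we assume $p\in\{2,3\}$ and set $e=5-p$. Thus $\{p,e\}=\{2,3\}$.

We use the following result of Artin, Rudakov and Shafarevich (see [RS] and the account in [Sh]). Let $\Lambda$ be an even lattice of signature $(1,21)$ with $\Lambda^*/\Lambda\simeq(\mathbb Z/p\mathbb Z)^{2\sigma}$ for some $1\leq\sigma\leq10$. For $p=2$, assume also that $x^2\in\mathbb Z$ for all $x\in\Lambda^*$. Then $\Lambda$ is the Picard lattice of a supersingular K3 surface over $k$.

Realizing configurations of rational double points by means of this result follows Shimada [Sh]. We need a negative definite root lattice $R$ of rank $21$ and an integer $n$, chosen as follows.

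| $p$ | $e$ | $R$ | $n$ |
|---|---|---|---|
| $2$ | $3$ | $A_1^{\oplus21}$ | $2$ |
| $3$ | $2$ | $A_2^{\oplus8}\oplus A_5$ | $6$ |

Recall that $A_r^*/A_r=\mathbb Z/(r+1)\mathbb Z$. For $1\leq j\leq r$, the largest self-intersection number in the coset $j$ is
$$-\frac{j(r+1-j)}{r+1}.\tag{6.1}$$
It is attained by the $j$-th fundamental weight, which has intersection number $0$ or $1$ with each simple root.

Let $\varpi\in R^*$ be the sum of the first fundamental weights of all summands of $R$. Its class in $R^*/R$ has order $n$. Take a vector $h$ orthogonal to $R$ with $h^2=n$, and set
$$\lambda=h/n+\varpi\quad\text{and}\quad\Lambda=(\mathbb Zh\oplus R)+\mathbb Z\lambda .$$

**Lemma 6.1.** *The lattice $\Lambda$ is the Picard lattice of a supersingular K3 surface. The orthogonal complement of $h$ in $\Lambda$ equals $R$.*

*Proof.* The vector $\lambda$ pairs integrally with $\mathbb Zh\oplus R$. Its square is
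$$\tfrac12-\tfrac{21}2=-10\quad(p=2),\qquad\qquad\tfrac16-\tfrac{16}3-\tfrac56=-6\quad(p=3).$$
So $\Lambda$ is an even lattice containing $\mathbb Zh\oplus R$ with index $n$. A multiple $j\lambda$ has integral $h$-coefficient only if $n\mid j$, which gives the second assertion.

For $p=2$, the group $\Lambda^*/\Lambda$ is a subquotient of $(\mathbb Z/2\mathbb Z)^{22}$ of order $2^{20}$. Write $E_1,\dots,E_{21}$ for the simple roots. The elements of $\Lambda^*$ are the vectors $\frac12(a_0h+\sum a_iE_i)$ with integers $a_i$ of even sum, and their squares are integers.

For $p=3$, the group $\Lambda^*/\Lambda$ is a subquotient of $(\mathbb Z/3\mathbb Z)^8\oplus(\mathbb Z/6\mathbb Z)^2$ of order $3^8$. So the result quoted above applies, with $\sigma=10$ and $\sigma=4$, respectively. ∎

Let $Y$ be such a K3 surface. Applying reflections and a sign, we may assume that $h$ is nef. The curves orthogonal to $h$ are then $(-2)$-curves that form a system of simple roots for $R$. A multiple of $h$ defines their contraction
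$$\rho\colon Y\longrightarrow\bar Y$$
onto a normal projective surface with rational double points. The class $\rho_*h$ is ample. Let $D$ be a Weil divisor on $\bar Y$ in the class $\rho_*\lambda$. It is ample, because $nD\sim\rho_*h$.

**Proposition 6.2.** *We have $H^1(\bar Y,\mathcal O_{\bar Y}(-eD))\neq0$.*

*Proof.* Let $\mu$ be the sum of fundamental weights, taken with respect to the exceptional curves, that represents the coset $-e\varpi+R$. It has the largest square in its coset. Set
$$M=-eh/n+\mu\in\Lambda ,$$
so that $\rho_*M\sim-eD$.

For $p=2$, the coset is $1$ in each summand. For $p=3$, it is $1$ in each copy of $A_2$, and $4$ in $A_5$. By (6.1), the square $M^2$ equals
$$\tfrac92-\tfrac{21}2=-6\quad(p=2),\qquad\qquad\tfrac23-\tfrac{16}3-\tfrac43=-6\quad(p=3).$$
In both cases, Riemann–Roch gives $\chi(\mathcal O_Y(M))=-1$. Hence $H^1(Y,\mathcal O_Y(M))\neq0$.

The divisor $M$ has non-negative degree on all exceptional curves, and the singularities are rational. So $R^1\rho_*\mathcal O_Y(M)=0$, by [Li, Theorem 12.1]. It remains to check that the inclusion $\rho_*\mathcal O_Y(M)\subset\mathcal O_{\bar Y}(-eD)$ is an equality.

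Otherwise, some local section of the larger sheaf has an exceptional polar divisor $P>0$, when regarded as a rational section of $\mathcal O_Y(M)$. As a section of $\mathcal O_Y(M+P)$, it does not vanish identically on any component of $P$. So $(\mu+P)\cdot P=(M+P)\cdot P\geq0$, and therefore
$$(\mu+P)^2=\mu^2+2(\mu+P)\cdot P-P^2>\mu^2 .$$
This contradicts the choice of $\mu$. ∎

## 7. Twisted cuspidal curves and Kodaira dimension

We keep the set-up of the previous section. Let $V\subset\bar Y$ be the smooth locus, and $K$ the function field. Note that $\omega_V$ is trivial.

Recall from [BM] that a *quasielliptic curve* is a regular twisted form of the cuspidal cubic $z^p=w^e$. This cubic admits infinitesimal translations in $z$, and scalings with weights $e$ for $z$ and $p$ for $w$. We twist it along these symmetries, as in [Ra] and [Mu].

**Proposition 7.1.** *There are a normal threefold $W$ and a flat projective morphism $\psi\colon W\to V$ with $\psi_*\mathcal O_W=\mathcal O_V$, whose generic fiber is quasielliptic, such that*
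$$\omega_W\simeq\psi^*\mathcal O_V(-p^rD)\quad\text{for some }r\geq0 .$$

*Proof.* By Proposition 6.2, we may apply Lemma 2.1 to $eD$. Replace $D$ by $p^rD$, restrict to $V$, and refine the covering so that $D$ has an equation $d_i$ on $V_i$. Since $pe=6$, we obtain functions with
$$f_i/d_i^6\in\mathcal O(V_i),\qquad g_{ij}/d_i^e\in\mathcal O(V_i\cap V_j),\qquad f_i-f_j=g_{ij}^p,\qquad f_i\notin K^p .$$

Let $W_i\subset\mathbb P^2\times V_i$ be the family of plane cubics with affine equation
$$z_i^p=w_i^e+f_i/d_i^6 .$$
On overlaps, the substitutions
$$d_i^ez_i-d_j^ez_j=g_{ij}\quad\text{and}\quad d_i^pw_i=d_j^pw_j$$
are invertible affine-linear coordinate changes. They respect the equations and satisfy the cocycle condition. So the $W_i$ glue to a family $\psi\colon W\to V$ of cuspidal cubics.

The morphism $\psi$ is smooth outside the irreducible divisor given by $w_i=0$. The generic point of this divisor lies in the generic fiber. Its maximal ideal is generated by $w_i$, because $K[z_i]/(z_i^p-f_i/d_i^6)$ is a field. Hence the generic fiber is regular, thus quasielliptic. Moreover, $W$ is regular in codimension one and locally a hypersurface, hence normal.

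Over $V_i$, the relative dualizing sheaf is generated by $\theta_i=dz_i/w_i^{e-1}$. The substitutions give
$$\theta_i=(d_i/d_j)^{p(e-1)-e}\,\theta_j=(d_i/d_j)\,\theta_j ,$$
because $p(e-1)-e=6-5=1$. So $\omega_{W/V}\simeq\psi^*\mathcal O_V(-D)$. The assertion follows since $\omega_V$ is trivial. ∎

We can now prove the last main result.

**Theorem 7.2.** *Suppose $p=2$ or $p=3$. Then there are a smooth projective threefold $X$, a K3 surface $Y$, and a morphism $f\colon X\to Y$ with $f_*\mathcal O_X=\mathcal O_Y$ and quasielliptic generic fiber, such that*
$$\kappa(X)=-\infty\quad\text{and}\quad\kappa(X_\eta)=\kappa(Y)=0 .$$

*Proof.* Let $X'$ be the closure in $\mathbb P^2\times Y$ of the generic fiber of $\psi$. By Cossart and Piltant [CP], there is a projective resolution $X\to X'$ that is an isomorphism over the regular locus. So the resulting morphism $f\colon X\to Y$ has the same generic fiber as $\psi$.

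This fiber is a geometrically integral plane cubic. Since $Y$ is normal, we get $f_*\mathcal O_X=\mathcal O_Y$. Both $X_\eta$ and $Y$ have trivial dualizing sheaf, hence Kodaira dimension zero.

As $W$ is normal and $X$ is proper, the birational map $W\dashrightarrow X$ is defined on a smooth open set whose complement has codimension at least two. Pulling back pluricanonical forms and extending them over this complement gives, for each $m\geq1$, an injection
$$H^0(X,\omega_X^{\otimes m})\subset H^0(W,\omega_W^{\otimes m})=H^0(V,\mathcal O_V(-mp^rD))=H^0(\bar Y,\mathcal O_{\bar Y}(-mp^rD)).$$
The group on the right vanishes because $D$ is ample. Thus $\kappa(X)=-\infty$. ∎

Together with [CZ], this determines the dimensions in which the conjecture holds, as far as the total space is concerned.

**Corollary 7.3.** *For $p=2$ and $p=3$, the inequality (1.1) holds for all fibrations of smooth projective varieties of dimension $n$ if and only if $n\leq2$. In fact, $C_{n,m}$ is false for all $n>m\geq2$.*

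*Proof.* The case of surfaces is in [CZ]. For $n>m\geq2$, choose abelian varieties $A$ and $A'$ of dimensions $m-2$ and $n-m-1$. Consider the induced morphism $X\times A\times A'\to Y\times A$. Its base and generic fiber have trivial dualizing sheaf, and its total space has Kodaira dimension $-\infty$. ∎

For fibrations whose generic fiber is a curve of arithmetic genus one, the restriction on the characteristic is necessary. Indeed, for $p\geq5$ such a fiber is smooth by Tate's theorem on genus change [Tt], and then (1.1) holds by [CZ].

## References

[BM] E. Bombieri and D. Mumford, *Enriques' classification of surfaces in char. p, III*, Invent. Math. 35 (1976).

[CEKZ] P. Cascini, S. Ejiri, J. Kollár and L. Zhang, *Subadditivity of Kodaira dimension does not hold in positive characteristic*, Comment. Math. Helv. 96 (2021).

[CP] V. Cossart and O. Piltant, *Resolution of singularities of threefolds in positive characteristic, I and II*, J. Algebra 320 (2008) and 321 (2009).

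[CZ] Y. Chen and L. Zhang, *The subadditivity of the Kodaira dimension for fibrations of relative dimension one in positive characteristics*, Math. Res. Lett. 22 (2015).

[De] O. Debarre, *Higher-dimensional algebraic geometry*, Springer, 2001.

[DI] P. Deligne and L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

[EZ] S. Ejiri and L. Zhang, *Iitaka's $C_{n,m}$ conjecture for 3-folds in positive characteristic*, Math. Res. Lett. 25 (2018).

[Hi] M. Hirokado, *A non-liftable Calabi–Yau threefold in characteristic 3*, Tohoku Math. J. 51 (1999).

[Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969).

[LR] N. Lauritzen and A. P. Rao, *Elementary counterexamples to Kodaira vanishing in prime characteristic*, Proc. Indian Acad. Sci. Math. Sci. 107 (1997).

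[Ma] Z. Maddock, *Regular del Pezzo surfaces with irregularity*, J. Algebraic Geom. 25 (2016).

[Mu] S. Mukai, *Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics*, Kyoto J. Math. 53 (2013).

[Ra] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique $p>0$*, in: C. P. Ramanujam, a tribute, Springer, 1978.

[RS] A. N. Rudakov and I. R. Shafarevich, *Surfaces of type K3 over fields of finite characteristic*, J. Soviet Math. 22 (1983).

[Sc] S. Schröer, *Some Calabi–Yau threefolds with obstructed deformations over the Witt vectors*, Compos. Math. 140 (2004).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[Sh] I. Shimada, *Rational double points on supersingular K3 surfaces*, Math. Comp. 73 (2004).

[Ta] Y. Takayama, *On Kodaira type vanishing for Calabi–Yau threefolds in positive characteristic*, arXiv preprint.

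[To] B. Totaro, *The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay*, J. Algebraic Geom. 28 (2019).

[Tt] J. Tate, *Genus change in inseparable extensions of function fields*, Proc. Amer. Math. Soc. 3 (1952).

[WW] J. Waldron and J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924 (2026).
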